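\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\usepackage{natbib}

\title{A Tight Space Bound on Hypergraph Vertex Cover\\ under Edge Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\ALG}{\textsc{Alg}}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\maketitle

\begin{abstract}
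We determine, up to a factor $n^{o(1)}$, the memory needed to beat the greedy
algorithm for vertex cover in $k$-uniform hypergraphs, for every $k\geq 3$.
Greedy reads the edges once, keeps $n$ bits, and has ratio $k$. We prove that
every randomized one-pass algorithm with ratio $k-\varepsilon$ needs
$n^{k-o(1)}$ bits, almost enough to store the whole hypergraph. The same
instances show that no randomized integral online algorithm beats $k$. The main
ingredient is a nearly complete hypergraph of Ruzsa--Szemer\'edi type, built by
sharing a secret among three endpoints of each edge.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Suppose that the edges of a $k$-uniform hypergraph on $n$ known vertices are
revealed in sequence, and that we want a small set of vertices meeting all of
them. This is set cover with frequency $k$, and for $k=2$ it is vertex cover.
The greedy algorithm takes all $k$ endpoints of each edge that is not yet
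covered. It has ratio $k$, never retracts a choice, and stores one bit per
vertex. With $\binom nk$ bits, one can instead store the input and solve the
problem exactly. How much memory does it take to do better than greedy?

For graphs, greedy is now known to be optimal in two senses.
\citet{TangZhang26} proved that no online algorithm beats $2$ under edge
arrivals, and \citet{Lu26} then settled the vertex-arrival model. The first of
these results rests on the blueprints of \citet{AJX26a,AJX26b}, who proved that
no one-pass semi-streaming algorithm beats $2$, answering a question of
\citet{ABBMS19} and \citet{DGR25}.

The streaming result fixes the ratio but leaves the space far from determined.
It gives a lower bound of $n^{1+\Omega(1/\log\log n)}$ bits, against the trivial
upper bound $O(n^2)$. The exponent comes from the Ruzsa--Szemer\'edi graphs of
\citet{FLNRRS02}, which have been the basis of such bounds since
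\citet{GKK12}. \citet{AJX26b} suggest that greedy may remain optimal up to
$n^2/\operatorname{polylog} n$ space. In that case there would be essentially
nothing between running greedy and storing everything.

\paragraph{Our result.}
We prove this all-or-nothing behavior, up to a factor $n^{o(1)}$, for every
$k\geq 3$. Any randomized one-pass algorithm with ratio $k-\varepsilon$ uses
$n^{k-o(1)}$ bits, even with unlimited running time
(Theorem~\ref{thm:main}). Both the ratio and the exponent are optimal. We know
of no earlier superlinear lower bound at ratio $k-\varepsilon$ for any
$k\geq3$. Our instances become $k$-partite after a small fraction of the
vertices is deleted, yet the algorithm cannot find an independent set of any
prescribed constant density. They also show that $k$ is the optimal ratio for
randomized integral online algorithms (Theorem~\ref{thm:online}).

The construction needs three endpoints per edge. It does not settle the case
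$k=2$.

\paragraph{Reduction and proof idea.}
We build $n^{k-1-o(1)}$ colorings of the vertices with $k$ colors, and label
each edge by one of them. Apart from a few exceptional vertices, an edge
receives all $k$ colors under every coloring except its own. Under its own
coloring, its endpoints receive independent random colors. The stream has
constantly many phases, and each phase has a hidden label. Few edges carry a
hidden label, so one color class is almost a cover. A martingale argument shows
that, in some phase, these few edges fall inside any given large set about as
often as uniformly random edges do. The algorithm therefore has to remember
them, and it does not yet know which they are.

The difficulty is to have so many colorings. Dense constructions based on sums
of squares \citep{Behrend46,AMS12} lose almost all vertices to boundary effects.
We work on a torus, where the sum-of-squares identity fails only on a small set
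of coordinates. Those coordinates can be checked separately at negligible cost,
provided that no endpoint learns which ones they are. We hide them by the
additive sharing used in private information retrieval \citep{CGKS98}, and we
check each share with the shifted inner products of \citet{FLNRRS02}. A check
needs two endpoints, and no endpoint may see every share. This is where three
endpoints are required.

\paragraph{Relation to blueprints.}
From \citet{AJX26a} and \citet{TangZhang26} we take the idea of revealing a
hidden index phase by phase, with the edges of each phase preserving all later
coordinates. We do not use blueprints themselves. The argument of Tang and
Zhang applies to fractional algorithms, and these achieve ratio $O(\log k)$ on
hypergraphs \citep{BN09,GN14}. A bound of $k$ for all $k$ must therefore exploit
integrality. The factor $k$ is also the threshold for polynomial-time
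algorithms under the Unique Games Conjecture \citep{KR08}, but that result says
nothing about space.

\paragraph{Positive results in restricted settings.}
For graphs, \citet{DGR25} beat $2$ with near-linear messages when the edges are
split among constantly many parties who speak in turn. For bipartite graphs,
\citet{ABKL23} use the regularity lemma to obtain nearly maximum matchings in
one pass and $o(n^2)$ space. For hypergraphs with a cover of size $q$, an exact
solution can be found in $\widetilde O(q^k)$ space \citep{CCEHMMV16}. In our
instances the optimum is linear in $n$.

\section{Preliminaries}

Throughout, $k\geq3$ is a constant and hypergraphs have no repeated edges. A
vertex set is \emph{independent} if it contains no edge, that is, if its
complement is a vertex cover. We write $\OPT$ for the minimum size of a vertex
cover and $\ALG$ for the size of the algorithm's output.

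A \emph{one-pass algorithm with space $s$} keeps a state of $s$ bits, updates it
arbitrarily after each edge, and computes its output from the final state. Its
random bits are free of charge. An \emph{online algorithm} has unlimited
memory, but must maintain a cover of the edges seen so far and may never remove
a vertex from it. In both models the input is fixed before the algorithm's
random bits are drawn.

\paragraph{Probabilistic tools.}
A random element of a finite set is \emph{$\eta$-uniform} if its law is within
total variation distance $\eta$ of uniform. By Cauchy--Schwarz, this holds
whenever its density with respect to the uniform law has variance at most
$\eta^2$.

We measure mutual information in nats. Let $A$ be an event determined by
$(X,Y,H)$. Suppose that $A$ would have probability at most $e^{-a}$ if $X$ and
$Y$ were drawn independently from their conditional laws given $H$. Then
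\begin{equation}
\label{eq:information}
\Pr[A]\leq\frac{I(X;Y\mid H)+1}{a}.
\end{equation}
Indeed, data processing for relative entropy gives
$I(X;Y\mid H)\geq a\Pr[A]-\ln 2$. We also use the inequality
$|\prod_a x_a-\prod_a y_a|\leq\sum_a|x_a-y_a|$ for numbers in $[0,1]$.

\section{A Tight Lower Bound}
\label{sec:lower-bound}

This section proves the two theorems below, given one combinatorial object that
we construct in Section~\ref{sec:schemes}.

\begin{theorem}
\label{thm:main}
Let $k\geq3$ and $\varepsilon,\delta>0$, and let $n$ be sufficiently large.
Suppose that a randomized one-pass algorithm, on every $n$-vertex $k$-uniform
hypergraph, outputs with probability at least $2/3$ a vertex cover of size at
most $(k-\varepsilon)\OPT$. Then it uses at least $n^{k-\delta}$ bits of space.
\end{theorem}

\begin{theorem}
\label{thm:online}
Let $k\geq3$ and $\varepsilon>0$. Every randomized integral online algorithm has
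a finite $k$-uniform input on which $\Ex[\ALG]\geq(k-\varepsilon)\OPT$.
\end{theorem}

\subsection{Proof Overview}

Our inputs are \emph{phased streams} of the following form. There is a set $\cI$
of $t$ labels, and \emph{hidden labels} $i_1,\ldots,i_P$ are drawn from it
independently and uniformly. For each phase $p\in[P]$ and label $j\in\cI$, there
is a distribution $\cE_{p,j}$, depending only on $i_1,\ldots,i_{p-1}$, that
returns either an edge or a blank. In phase $p$ we draw $m$ independent samples
from $\cE_{p,j}$ for every $j\in\cI$, and reveal the distinct edges among them in
a fixed order. We require that no edge can occur in two phases.

A vertex set $J$ is \emph{$\beta$-heavy in phase $p$} if a sample from
$\cE_{p,i_p}$ is an edge inside $J$ with probability at least $\beta$. For an
arbitrarily small constant $\alpha>0$, we will arrange two properties:
\begin{enumerate}
    \item Every outcome has a vertex cover of size at most $(1/k+2\alpha)n$.
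    \item For every choice of hidden labels, every set of at least $\alpha n$
    vertices is $\beta$-heavy in some phase.
\end{enumerate}
Here $P$ and $\beta>0$ will be constants, and $m=\Omega(n)$. The next lemma turns
the second property into a lower bound.

\begin{lemma}
\label{lem:memory}
Suppose that a phased stream has the second property. A one-pass algorithm with
space $s$ outputs a vertex cover of size at most $(1-\alpha)n$ with probability
at most
$$
\frac{P\,(s/t+1)}{\beta m}.
$$
The same bound holds for an online algorithm, with $n$ in place of $s$.
\end{lemma}

\begin{proof}
By averaging, we may assume that the algorithm is deterministic. Let $J$ be the
complement of its output, and fix a phase $p$. Let $H$ consist of the hidden
labels and samples of the earlier phases. Let $X_j$ be the $m$ samples from
$\cE_{p,j}$, and let $Y$ be the state after phase $p$.

Given $H$, the variables $X_j$ are independent, so $\sum_jI(X_j;Y\mid H)\leq s$.
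The label $i_p$ is uniform and independent of $H$, $Y$, and all $X_j$. Hence
$$
I(X_{i_p};Y\mid H,i_p)\leq s/t.
$$
The later phases are generated from $(H,i_p)$ and fresh randomness, and $J$ is a
function of $Y$ and those phases. By data processing,
$I(X_{i_p};J\mid H,i_p)\leq s/t$.

Let $A_p$ be the event that $J$ is $\beta$-heavy in phase $p$ but contains no edge
of $X_{i_p}$. If $J$ and $X_{i_p}$ were independent given $(H,i_p)$, this event
would have probability at most $(1-\beta)^m\leq e^{-\beta m}$. By
\eqref{eq:information},
$$
\Pr[A_p]\leq\frac{s/t+1}{\beta m}.
$$
If $J$ is independent and $|J|\geq\alpha n$, then some $A_p$ occurs. A union
bound proves the first claim.

For an online algorithm, let $Y$ be the set of unselected vertices after phase
$p$, which takes $n$ bits to describe. It contains no edge of phase $p$. It also
contains $J$, so it is heavy whenever $J$ is. The argument applies with $Y$ in
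place of $J$ in the definition of $A_p$.
\end{proof}

The lemma gives $s=\Omega(nt)$. Our task is therefore to obtain both properties
with $t$ close to $n^{k-1}$.

\subsection{The Hypergraph Construction}

We index the endpoints of an edge, and also the colors, by $\Z_k$. The following
object describes a single phase. It resembles a distributed point function
\citep{GI14}: the $k$ keys behave alike at every label but one, and no single key
reveals that label.

\begin{definition}[Scheme]
\label{def:scheme}
A \emph{scheme} consists of finite sets $\cI$ of labels, $\cX$ of seeds, and
$\cK$ of keys, a shift function $\varphi:\cK\times\cI\to\Z_k$, a relation saying
which seeds and keys \emph{kill} which labels, and, for each $i\in\cI$, a
distribution $\cD_i$ on tuples $(x_a,\kappa_a)_{a\in\Z_k}$ of seeds and keys. It
has \emph{error $\eta$} if the following hold for every $i\in\cI$.
\begin{enumerate}
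    \item[(S1)] A uniform seed kills $i$ with probability at most $\eta$, and so
    does a uniform key.

    \item[(S2)] For every $j\neq i$ and every tuple in the support of $\cD_i$,
    either one of its seeds or keys kills $j$, or the $k$ shifts
    $\varphi(\kappa_a,j)$ are equal.

    \item[(S3)] Under $\cD_i$, the vector $(\varphi(\kappa_a,i))_a$ is uniform
    on $\Z_k^k$, each $\kappa_a$ is $\eta$-uniform, and the $k$ keys are all equal
    with probability at most $\eta$.

    \item[(S4)] For all functions $g_a:\cX\times\cK\to[0,1]$,
    $$
    \left|\Ex_{\cD_i}\prod_ag_a(x_a,\kappa_a)
    -\Ex_{\cD_i}\prod_a\bar g_a(\kappa_a)\right|\leq\eta,
    $$
    where $\bar g_a(\kappa)$ is the average of $g_a(x,\kappa)$ over $x\in\cX$.
\end{enumerate}
\end{definition}

Section~\ref{sec:schemes} proves that there are schemes with very many labels
and short keys.

\begin{theorem}[Scheme theorem]
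\label{thm:scheme}
For every $k\geq3$ and $\eta,\delta>0$, there is a sequence of schemes with error
$\eta$ along which
$$
|\cX|\to\infty,\qquad |\cI|\geq|\cX|^{k-1-\delta},\qquad |\cK|=|\cX|^{o(1)}.
$$
The ratio of consecutive values of $\log|\cX|$ tends to $1$.
\end{theorem}

Fix a scheme with error $\eta$ and a number $P$ of phases. The vertex set is
$$
V=\Z_k\times\cX\times\cK^P.
$$
A vertex $v=(c_0,x,\kappa^1,\ldots,\kappa^P)$ has an initial color, one seed, and
one key for each phase. Its \emph{color after phase $p$} is
$$
c_p(v)=c_0+\sum_{q=1}^p\varphi(\kappa^q,i_q).
$$
Given the hidden labels, a vertex is determined by its seed, its keys, and any
one of its colors.

To sample from $\cE_{p,j}$, draw $(x_a,\kappa_a)_a$ from $\cD_j$, and
independently draw a uniform $\omega\in\cK^{P-p}$. For each $a\in\Z_k$, let $v_a$
be the vertex with
\begin{itemize}
    \item seed $x_a$ and $p$-th key $\kappa_a$;
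    \item later keys $(\kappa^{p+1},\ldots,\kappa^P)=\omega$, the same for all $a$;
    \item uniform earlier keys $\kappa^1,\ldots,\kappa^{p-1}$, drawn independently
    for each $a$;
    \item color $c_{p-1}(v_a)=a$.
\end{itemize}
Return a blank if the keys $\kappa_a$ are all equal, and return the edge
$\{v_a:a\in\Z_k\}$ otherwise.

The endpoints have different colors $c_{p-1}$, so they are distinct. The
distribution depends on no hidden label beyond $i_{p-1}$. An edge of an earlier
phase has equal $p$-th keys, so it cannot recur in phase $p$. Thus we have
defined a phased stream.

\paragraph{A Toy Example.}
Take a single seed, let $\cI=[t]$ and $\cK=\Z_k^t$, and let $\varphi(\kappa,j)$ be
the $j$-th entry of $\kappa$. Nothing kills any label. Under $\cD_i$, the keys
have independent uniform entries in position $i$ and share a uniform entry in
every other position. This is a scheme with error $k^{1-k}$, and appending
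unused independent random bits to the keys makes the error arbitrarily small.

An edge with label $j\neq i_p$ starts with all $k$ colors, and its endpoints
receive equal shifts from then on. It therefore ends with all $k$ colors. An edge
with label $i_p$ ends with independent random colors. The weakness of this
example is that it has only $O(\log n)$ labels.

\subsection{Analysis}

We begin with the small cover.

\begin{lemma}
\label{lem:cover}
For every outcome, there is a set $Z$ of at most $2P\eta n+Pm$ vertices such that
every edge disjoint from $Z$ receives all $k$ colors under $c_P$. In particular,
$$
\OPT\leq n/k+2P\eta n+Pm.
$$
\end{lemma}

\begin{proof}
For each $p$, put into $Z$ every vertex whose seed or $p$-th key kills $i_p$,
together with one endpoint of each edge sampled from $\cE_{p,i_p}$. The size
bound follows from (S1).

Consider an edge of phase $p$ that avoids $Z$. Its label differs from $i_p$, and
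none of its seeds or $p$-th keys kills $i_p$. By (S2), its endpoints receive the
same shift in phase $p$. They have the same later keys, so they also receive the
same later shifts. Since their colors $c_{p-1}$ are distinct, so are their colors
$c_P$. Hence $Z$ and the $n/k$ vertices with $c_P=0$ form a cover.
\end{proof}

Next we show that no large set can avoid the hidden edges in all phases.

\begin{lemma}
\label{lem:heavy}
For every choice of hidden labels, every $J\subseteq V$ with $|J|\geq\alpha n$ is
$\beta$-heavy in some phase, where
$$
\beta=\alpha^k-\frac{k}{\sqrt P}-(k+2)\eta.
$$
\end{lemma}

\begin{proof}
Let $v$ be a uniform vertex. For $p=1,\ldots,P+1$, define
$$
f_p=\Pr\bigl[v\in J\mid c_{p-1},\kappa^p,\ldots,\kappa^P\bigr].
$$
Since $c_p=c_{p-1}+\varphi(\kappa^p,i_p)$, the conditioning becomes coarser as $p$
grows. The differences $f_p-f_{p+1}$ are therefore orthogonal, and
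$\sum_p\Ex(f_p-f_{p+1})^2\leq1$. Choose $p\in[P]$ with
\begin{equation}
\label{eq:stable}
\Ex|f_p-f_{p+1}|\leq1/\sqrt P.
\end{equation}
We write these two functions as $f_p(c,\kappa,\omega)$ and $f_{p+1}(c,\omega)$,
where $\omega$ lists the keys after the $p$-th.

Generate $v_0,\ldots,v_{k-1}$ as in the definition of $\cE_{p,i_p}$. Given $\omega$
and the tuple drawn from $\cD_{i_p}$, these vertices are independent, and $v_a$
lies in $J$ with probability $g_a^\omega(x_a,\kappa_a)$, where
$$
g_a^\omega(x,\kappa)
=\Pr\bigl[v\in J\mid c_{p-1}=a,\ \text{seed }x,\ \kappa^p=\kappa,\
\text{later keys }\omega\bigr].
$$
The average of this function over $x$ is $f_p(a,\kappa,\omega)$. Applying (S4) for
each $\omega$ gives
$$
\Pr[v_a\in J\text{ for all }a]\geq\Ex\prod_af_p(a,\kappa_a,\omega)-\eta.
$$
Each $\kappa_a$ is $\eta$-uniform and independent of $\omega$. Under a uniform
vertex, $(c_{p-1},\kappa^p,\omega)$ is uniform. So \eqref{eq:stable} implies
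$$
\sum_a\Ex\bigl|f_p(a,\kappa_a,\omega)
-f_{p+1}(a+\varphi(\kappa_a,i_p),\omega)\bigr|
\leq\frac{k}{\sqrt P}+k\eta.
$$
By (S3), the colors $a+\varphi(\kappa_a,i_p)$ are independent and uniform, and
they are independent of $\omega$. Jensen's inequality yields
$$
\Ex\prod_af_{p+1}(a+\varphi(\kappa_a,i_p),\omega)
=\Ex_\omega\Bigl[\Pr[v\in J\mid\omega]^k\Bigr]\geq\alpha^k.
$$
Finally, the sample is a blank with probability at most $\eta$. Combining these
estimates proves the lemma.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:online}]
Assume that $\varepsilon,\delta<1$, and set
$$
\alpha=\frac{\varepsilon}{k(2k+1)},\qquad
P=\left\lceil\frac{16k^2}{\alpha^{2k}}\right\rceil,\qquad
\eta=\min\left\{\frac{\alpha^k}{4(k+2)},\frac{\alpha}{2P}\right\}.
$$
Take the schemes of Theorem~\ref{thm:scheme} with parameters $\eta$ and $\delta/2$.
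Then
$$
n=k\,|\cX|\,|\cK|^P=|\cX|^{1+o(1)}
\qquad\text{and}\qquad
t\geq n^{k-1-\delta/2-o(1)}.
$$
Let $m=\lfloor\alpha n/P\rfloor$. Lemmas~\ref{lem:cover} and~\ref{lem:heavy} give
the two properties from the overview, with $\beta=\alpha^k/2$.

A $(k-\varepsilon)$-approximate cover has size at most
$$
(k-\varepsilon)(1/k+2\alpha)n\leq(1-\varepsilon/k+2k\alpha)n=(1-\alpha)n.
$$
By Lemma~\ref{lem:memory}, a one-pass algorithm that finds one with probability
$2/3$ satisfies
$$
s\geq t\left(\frac{2\beta m}{3P}-1\right)\geq n^{k-\delta/2-o(1)}.
$$
For an arbitrary large $n$, use the largest instance with at most $n$ vertices and
add isolated vertices. That instance has $n^{1-o(1)}$ vertices, so
Theorem~\ref{thm:main} follows.

For an online algorithm, the bound in Lemma~\ref{lem:memory} tends to $0$. Some
fixed outcome therefore has $\Ex[\ALG]\geq(1-\alpha-o(1))n$ and
$\OPT\leq(1/k+2\alpha)n$. Since
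$$
\frac{1-\alpha}{1/k+2\alpha}>k-k(2k+1)\alpha=k-\varepsilon,
$$
Theorem~\ref{thm:online} follows.
\end{proof}

\section{Dense Schemes}
\label{sec:schemes}

We now prove Theorem~\ref{thm:scheme}. Labels will be codewords of length $d$.
For a tuple drawn from $\cD_i$, the seeds will kill every $j\neq i$ that agrees
with $i$ on a small set $S$ of positions. The keys will handle every $j$ that
disagrees with $i$ somewhere on $S$. A seed takes $\Theta(d\log d)$ bits, and a key
takes only $O(d)$.

Fix an integer $h$ with $(k-1)\frac{h-1}{h+2}>k-1-\delta$, and let $r=5(h+2)$. The
sequence of schemes is indexed by an integer $B\to\infty$, with
$$
N=B^h,\qquad Q=B^{h+2},\qquad d=Q^5=B^r.
$$
Implicit constants may depend on $k$, $\eta$, and $\delta$. We divide $[d]$ into
$d/B$ blocks of size $B$. A set $S\subseteq[d]$ is \emph{sparse} if it has at most
$r$ elements in each block.

\subsection{Labels and Seeds}

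Consider the alphabet
$$
\Sigma=\Bigl\{(u_a)_{a\in\Z_k}\in\Z^k:\ \sum_au_a=0,\ \ 0\leq u_a<N
\text{ for }a\neq0\Bigr\},
$$
which has $N^{k-1}$ symbols. Let $\cI\subseteq\Sigma^d$ be a maximal set of words
at pairwise Hamming distance at least $d/h$. A Hamming ball of radius $d/h$ has at
most $2^d|\Sigma|^{d/h}$ words, so
$$
|\cI|\geq2^{-d}N^{(k-1)(1-1/h)d}.
$$
Let $\cX=\Z_Q^d$. By the choice of $h$, we have $|\cI|\geq|\cX|^{k-1-\delta}$ for
large $B$. For a label $i$, let $u_a(i)\in\Z^d$ list the $a$-th entries of its
symbols. Thus $\sum_au_a(i)=0$.

For $z\in\Z_Q$, let $\|z\|$ be the absolute value of its representative in
$(-Q/2,Q/2]$. For $z\in\cX$, define
$$
\Psi(z)=\sum_{\ell=1}^d\frac{\|z_\ell\|^2}{Q^2}
\qquad\text{and}\qquad
S(z)=\{\ell:\|z_\ell\|>Q/2-kN\}.
$$
Let $\nu$ be the distribution on $\cX$ proportional to $e^{\Psi(z)}$. It is a
product distribution. Put $\mu=\Ex_\nu\Psi$, and write the density of $\nu$ with
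respect to the uniform law as $We^{\Psi(z)-\mu}$. Then $\ln W$ is the relative
entropy of $\nu$ from uniform, so $W\geq1$. Set
$$
\Delta=\frac{d}{4khQ^2}=\frac{Q^3}{4kh}.
$$

Call $z$ \emph{good} if $|\Psi(z)-\mu|\leq\Delta$ and $S(z)$ is sparse. Each term
of $\Psi$ lies in $[0,1/4]$. By Hoeffding's inequality, the first condition fails
under $\nu$ with probability at most $2e^{-32\Delta^2/d}=o(1)$. Each position
belongs to $S(z)$ independently, with probability at most
$e^{1/4}(2kN+1)/Q\leq4k/B^2$. So the second condition fails with probability at
most $d\,(4k/B)^{r+1}=o(1)$. Let $\nu^*$ be $\nu$ conditioned on being good. For
large $B$, its density is at most $2We^{\Delta}$.

Following \citet{AR94}, fix a multiset $\Lambda\subseteq\cX$ of size
$\lceil We^{2\Delta}\rceil$ such that
\begin{equation}
\label{eq:bias}
\bigl|\Ex_{\lambda\in\Lambda}\chi(\lambda)\bigr|^2
\leq\frac{4\ln(5|\cX|)}{|\Lambda|}
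\end{equation}
for every nontrivial character $\chi$ of $\cX$. A random multiset works with
positive probability, by Hoeffding's inequality for the real and imaginary parts
and a union bound.

A seed $x$ \emph{kills} a label $j$ if
$$
\Psi\bigl(x+\lambda-u_a(j)\bigr)\geq\mu+3\Delta
\qquad\text{for some }\lambda\in\Lambda\text{ and }a\in\Z_k.
$$
The seeds of $\cD_i$ are
\begin{equation}
\label{eq:seeds}
x_a=z+u_a(i)-\lambda_a,
\end{equation}
where $z\sim\nu^*$ and the $\lambda_a$ are independent uniform elements of
$\Lambda$.

\begin{lemma}
\label{lem:seeds}
The seeds have the following properties.
\begin{enumerate}
    \item[(a)] A uniform seed kills any given label with probability $o(1)$.
    \item[(b)] If a label $j\neq i$ agrees with $i$ on $S(z)$, then one of the seeds
    in \eqref{eq:seeds} kills $j$.
    \item[(c)] Uniformly over $u\in\cX$ and functions $g:\cX\to[0,1]$ with average
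    $\bar g$,
    $$
    \Ex_{z\sim\nu^*}\bigl|\Ex_{\lambda\in\Lambda}\,g(z+u-\lambda)-\bar g\bigr|=o(1).
    $$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The density of $\nu$ is at least $We^{3\Delta}$ on the set
$\{\Psi\geq\mu+3\Delta\}$. This set therefore has uniform measure at most
$1/(We^{3\Delta})$. A union bound over $\lambda$ and $a$ gives probability at most
$2ke^{-\Delta}$.

(b) Let $\ell$ be a position where $i$ and $j$ differ, and let $w_a$ be the
$\ell$-th entry of $u_a(i)-u_a(j)$. These integers sum to zero, are not all zero,
and satisfy $|w_a|<kN$. Represent $z_\ell$ in $(-Q/2,Q/2]$. Since $\ell\notin S(z)$,
we have $|z_\ell+w_a|<Q/2$, and so
$$
\sum_a\|z_\ell+w_a\|^2=\sum_a(z_\ell+w_a)^2
=kz_\ell^2+\sum_aw_a^2\geq k\|z_\ell\|^2+1.
$$
There are at least $d/h$ such positions, and at all other positions every $w_a$ is
zero. Hence
$$
\sum_a\Psi\bigl(z+u_a(i)-u_a(j)\bigr)
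\geq k\Psi(z)+\frac{d}{hQ^2}
\geq k(\mu-\Delta)+4k\Delta.
$$
Some term is at least $\mu+3\Delta$. Since $z+u_a(i)=x_a+\lambda_a$, the
corresponding seed kills $j$.

(c) By Parseval's identity and \eqref{eq:bias}, the mean square of the difference
over a uniform $z$ is at most $4\ln(5|\cX|)/|\Lambda|$. Under $\nu^*$, the mean
square is therefore at most
$$
2We^{\Delta}\cdot\frac{4\ln(5|\cX|)}{|\Lambda|}
\leq8\ln(5|\cX|)\,e^{-\Delta}=o(1),
$$
because $\ln|\cX|=Q^5\ln Q$.
\end{proof}

\subsection{Sharing the Sparse Set}

A \emph{test family with range $R$} is a finite set whose elements, called tests,
each specify a function $\cI\to R$. Distinct tests may specify the same function.
A tuple of tests is again a test, evaluated coordinatewise. When $i$ is fixed, we
say that $j$ \emph{passes} a test $\tau$ if $\tau(j)=\tau(i)$.

The next lemma checks agreement on $S$ with three tests of constant range. No one
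of them carries any information about $S$ or $i$.

\begin{lemma}
\label{lem:sharing}
There is a test family $\cT$ with a range of size $16$ and
$\log|\cT|=\Theta(d)$ that has the following property. For every label $i$ and
every sparse set $S$, there are jointly distributed tests $\tau_1,\tau_2,\tau_3$,
each uniform on $\cT$, such that every label passing all three agrees with $i$
on $S$.
\end{lemma}

\begin{proof}
Encode the symbols of $\Sigma$ injectively with $b=O(\log B)$ bits, and view a label
as a matrix in $\F_2^{d\times b}$. Let $\cM$ be the vector space of block-diagonal
matrices over $\F_2$ with $d/B$ blocks, each of shape $r\times B$. Then
$|\cM|=2^{rd}$, and for $M\in\cM$ the product $Mj$ has $b'=rdb/B$ bits. Since $S$ is
sparse, there is $M_S\in\cM$ such that $M_Sj$ contains all rows of $j$ indexed
by $S$.

Let $D=16b'$. Fix a map $C:\F_2^{b'}\to\{-1,1\}^D$ under which the images of distinct
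points have inner product at most $D/2$ in absolute value. A random map works with
positive probability, since each pair fails with probability at most $2e^{-D/8}$.
For $M\in\cM$ and $\xi\in\Z_{4D}^D$, define
$$
\pi_{M,\xi}(j)=
\left\lfloor\frac{\langle\xi,C(Mj)\rangle\bmod4D}{D}\right\rfloor\in\Z_4.
$$
Let $\cT=(\cM\times\Z_{4D}^D)^2$ be the family of pairs of such tests. Since
$D\log D=o(d)$, we have $\log|\cT|=\Theta(d)$.

Suppose that $\xi'=\xi+2C(Mi)$. At $i$, the inner products with $\xi'$ and $\xi$
differ by $2D$, so $\pi_{M,\xi'}(i)-\pi_{M,\xi}(i)=2$. If $Mj\neq Mi$, then at $j$
they differ modulo $4D$ by an integer of absolute value at most $D$, so
$\pi_{M,\xi'}(j)-\pi_{M,\xi}(j)\in\{-1,0,1\}$. Consequently,
\begin{equation}
\label{eq:pair}
\text{if $j$ passes both $\pi_{M,\xi}$ and $\pi_{M,\xi'}$, then $Mj=Mi$.}
\end{equation}

Choose $M_1,M_2,M_3\in\cM$ uniformly subject to $M_1+M_2+M_3=M_S$. Choose independent
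uniform $\xi_1,\xi_2,\xi_3$, and put $\xi'_q=\xi_q+2C(M_qi)$. Define
$$
\tau_1=(\pi_{M_1,\xi_1},\pi_{M_2,\xi'_2}),\qquad
\tau_2=(\pi_{M_2,\xi_2},\pi_{M_3,\xi'_3}),\qquad
\tau_3=(\pi_{M_3,\xi_3},\pi_{M_1,\xi'_1}).
$$
Any two of the matrices are independent and uniform. Given the matrices, so are the
two vectors used in any one test. Thus each $\tau_q$ is uniform on $\cT$. If $j$
passes all three tests, then \eqref{eq:pair} gives $M_qj=M_qi$ for $q=1,2,3$. Adding
these equations yields $M_Sj=M_Si$.
\end{proof}

\subsection{Guards}

The three tests must go to different endpoints, yet the shifts must respond to
their conjunction. A \emph{guard} lets one endpoint keep a test and hand another
endpoint an independent substitute for it.

\begin{lemma}
\label{lem:guard}
Let $\cU$ be a test family with range $R$, and let $\zeta>0$. There are an integer
$L$, depending only on $|R|$ and $\zeta$, and a set $\cG$ of
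$O_{|R|,\zeta}(|\cU|^{L+1})$ guards, such that a uniform guard kills any given label
with probability at most $\zeta$. Moreover, for each label $i$ there is a randomized
map from $\tau\in\cU$ to $(G,\tau')\in\cG\times\cU^L$ with the following properties.
\begin{enumerate}
    \item[(a)] The test $\tau'$ is uniform and is drawn from fresh randomness.
    \item[(b)] If $\tau$ is uniform, then $G$ is $\zeta$-uniform.
    \item[(c)] If $j$ passes $\tau'$ and $G$ does not kill $j$, then $j$ passes $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\lceil1/\zeta\rceil$. A guard consists of tests
$\sigma_0,\ldots,\sigma_L\in\cU$ and a function $F:R^{L+1}\to[q]$. It kills $j$ if
$F(\sigma_0(j),\ldots,\sigma_L(j))=1$. For a uniform guard, this has probability $1/q$.

Given $\tau$, draw a uniform $\tau'\in\cU^L$. Insert $\tau$ into it at a uniform
position $\ell$ to obtain $\sigma_0,\ldots,\sigma_L$. Let
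$\rho=(\sigma_0(i),\ldots,\sigma_L(i))$, and let $R_\ell$ be the set of $|R|-1$ points
that differ from $\rho$ in coordinate $\ell$ and nowhere else. Choose $F$ uniformly
subject to $F=1$ on $R_\ell$.

Property (a) is immediate. If $j$ passes $\tau'$ but not $\tau$, its vector of values
lies in $R_\ell$, so $G$ kills $j$. This proves (c).

If $\tau$ is uniform, then $(\sigma_0,\ldots,\sigma_L)$ is uniform and independent of
$\ell$. Given these tests, the density of $F$ with respect to a uniform function is
$$
\frac1{L+1}\sum_{\ell=0}^Lq^{|R|-1}\,\mathbf 1[F=1\text{ on }R_\ell].
$$
The sets $R_\ell$ are disjoint, so the summands are independent under the uniform
law. The variance is at most $q^{|R|-1}/(L+1)$, which is below $\zeta^2$ for large
$L$. This proves (b).
\end{proof}

Set $\zeta=\eta/(4k)$. Given a label $i$ and a sparse set $S$, we generate a
\emph{chain} $(G_1,G_2,\theta)$ as follows. Draw $\tau_1,\tau_2,\tau_3$ from
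Lemma~\ref{lem:sharing}. Apply Lemma~\ref{lem:guard} to $\tau_1$, obtaining
$(G_1,\tau')$. Apply it again to the test $(\tau_2,\tau')$, obtaining $(G_2,\tau'')$.
Finally, let $\theta=(\tau_3,\tau'')$.

Write $\cG_1$, $\cG_2$, and $\Theta$ for the sets in which these three objects lie,
and from now on write $R$ for the range of $\Theta$. These sets do not depend on $i$
or $S$. Each of $\cG_1,\cG_2,\Theta$ has size $2^{O(d)}$, and $|R|=O(1)$.

\begin{lemma}
\label{lem:chain}
In a chain, each of $G_1$ and $G_2$ is $\zeta$-uniform, and $\theta$ is uniform. If
$j$ passes $\theta$ and neither guard kills $j$, then $j$ agrees with $i$ on $S$.
\end{lemma}

\begin{proof}
Each of $\tau_1$, $(\tau_2,\tau')$, and $(\tau_3,\tau'')$ is uniform, by
Lemma~\ref{lem:sharing} and Lemma~\ref{lem:guard}(a). The first claim then follows
from Lemma~\ref{lem:guard}(b).

For the second claim, $j$ passes $\tau_3$ and $\tau''$. As $G_2$ does not kill it, it
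passes $\tau_2$ and $\tau'$. As $G_1$ does not kill it, it passes $\tau_1$. Now apply
Lemma~\ref{lem:sharing}.
\end{proof}

\subsection{Proof of the Scheme Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
An \emph{item} is a triple $(\theta,\rho,y)\in\Theta\times R\times\Z_k$. It
\emph{fires} at $j$ if $\theta(j)=\rho$. Let $T=\lceil|R|/\zeta^2\rceil$. A key
consists of a guard from $\cG_1$, a guard from $\cG_2$, and a list of $T+1$ items. It
kills $j$ if one of its guards does. Its shift $\varphi(\kappa,j)$ is the sum of $y$
over its items that fire at $j$.

We have $\log|\cK|=O(d)$ and $\log|\cX|=d\log Q$. Together with the bound on $|\cI|$,
this gives all the size claims.

To sample from $\cD_i$, draw $z$ and the seeds as in \eqref{eq:seeds}. Draw $k$
independent chains $(G_1^a,G_2^a,\theta^a)$, $a\in\Z_k$, for $i$ and $S(z)$. Draw a
common list of $T$ uniform items and independent uniform values $y_a\in\Z_k$. The key
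$\kappa_a$ consists of
\begin{itemize}
    \item the guards $G_1^{a+1}$ and $G_2^{a+2}$;
    \item the common list, with the extra item $(\theta^a,\theta^a(i),y_a)$ inserted
    at a uniform position.
\end{itemize}
We verify the four conditions for large $B$.

\emph{Condition (S1).} For seeds, this is Lemma~\ref{lem:seeds}(a). A uniform key
kills a label with probability at most $2\zeta\leq\eta$.

\emph{Condition (S2).} Let $j\neq i$, and suppose that no key kills $j$ and the shifts
at $j$ are not all equal. Then some extra item fires, so $j$ passes some $\theta^a$.
Both guards of chain $a$ belong to keys in the tuple, so neither kills $j$. By
Lemma~\ref{lem:chain}, $j$ agrees with $i$ on $S(z)$. By Lemma~\ref{lem:seeds}(b), a
seed kills $j$.

\emph{Condition (S3).} Every extra item fires at $i$. Thus $\varphi(\kappa_a,i)$ is
$y_a$ plus a common term, and the vector of shifts is uniform. If all keys are equal,
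then so are the extra items, and in particular $\theta^0=\theta^1$. This has
probability $1/|\Theta|=o(1)$.

We show that $\kappa_a$ is $3\zeta$-uniform even given $z$. Since $k\geq3$, the indices
$a$, $a+1$, and $a+2$ are distinct. Given $z$, the three parts of $\kappa_a$ are
therefore independent. Each guard is $\zeta$-uniform. The extra item is uniform among
the items that fire at $i$, which form a $1/|R|$ fraction of all items. So the density
of the list with respect to a uniform list is
$$
\frac{|R|}{T+1}\cdot\bigl(\text{number of its items that fire at }i\bigr).
$$
Its variance is at most $|R|/(T+1)\leq\zeta^2$, so the list is also $\zeta$-uniform.

\emph{Condition (S4).} Given $z$ and the keys, the elements $\lambda_a$ are
independent and uniform. The difference in (S4) is therefore at most
$$
\sum_a\Ex_{z,\kappa_a}
\Bigl|\Ex_{\lambda\in\Lambda}\,g_a\bigl(z+u_a(i)-\lambda,\kappa_a\bigr)
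-\bar g_a(\kappa_a)\Bigr|.
$$
Replacing $\kappa_a$ by a uniform key independent of $z$ changes each term by at most
$3\zeta$. After this replacement, Lemma~\ref{lem:seeds}(c), applied to each fixed key,
bounds the term by $o(1)$. The sum is at most $3k\zeta+o(1)\leq\eta$.
\end{proof}

\section*{Declaration on the Use of AI Tools}

This paper and its proofs were produced by an AI system. They have not been refereed
or machine-checked.

\end{document}
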